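\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Sc}{\mathcal C}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\VN}{\mathrm{VN}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\numberwithin{equation}{section}
\begin{document}

\title{\bf THE SHARP HAUSDORFF--YOUNG INEQUALITY FOR TRACE NORMS AND LIE GROUPS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $1<p<2$ and $q=p/(p-1)$. We show that the Babenko--Beckner inequality holds, with no loss in the constant, for functions with values in the trace ideal $\Sc^r$, or in a non-commutative $L^r$ space, whenever $p\le r\le q$. The proof rests on a bound for the dependence of $\|A+B\|_r^r+\|A-B\|_r^r$, to second order, on the phase of $B$. We deduce the best constant in the Hausdorff--Young inequality, for every $p$, for the Weyl transform, for the Heisenberg groups, and for all simply connected solvable Lie groups: it is the Euclidean constant of the same dimension. This completes results obtained by Klein and Russo in 1978 for even integers $q$. We also show that on every Lie group the best constant for functions supported in a small ball tends to the Euclidean one as the ball shrinks, which answers a question of Cowling, Martini, M\"uller and Parcet.
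\end{abstract}

\section{Introduction}

This paper identifies the best constant in several non-commutative Hausdorff--Young inequalities; the results are Theorems \ref{vector}--\ref{local}. They come from asking which sharp inequalities for $L^r$ function spaces remain valid, with the same constants, in the trace ideals $\Sc^r$.

Throughout, $1<p<2$ and $q=p/(p-1)$, unless we say otherwise. A classical example is Clarkson's inequality
\[
\left(\|f+g\|_p^q+\|f-g\|_p^q\right)^{1/q}\le 2^{1/q}\left(\|f\|_p^p+\|g\|_p^p\right)^{1/p},
\]
which is the Hausdorff--Young inequality for $L^p$-valued functions on the group with two elements. It holds in $\Sc^p$ too; see \cite{BCL}. The finer inequality of Hanner was carried over to $\Sc^p$ in \cite{BCL} for part of the range of exponents, and Carlen and Lieb \cite{CL} proposed to reach the rest through a rearrangement inequality for $\|A+B\|_p^p+\|A-B\|_p^p$. Their conjectures fail for general matrices \cite{Ch}, but Hein\"avaara \cite{He} obtained Hanner's inequality by showing that the real span of any two elements of $\Sc^p$ embeds isometrically in $L^p$. (See \cite{KM} for another proof when the exponent is at least $3$.)

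On $\R^n$, with $\widehat f(\xi)=\int f(x)e^{2\pi i\xi\cdot x}dx$, the sharp Hausdorff--Young inequality is
\begin{equation}\label{beck}
\|\widehat f\|_q\le \beta_p^{\,n}\|f\|_p\ ,\qquad \beta_p=\left(p^{1/p}/q^{1/q}\right)^{1/2}.
\end{equation}
It is due to Babenko \cite{Bab} for even integers $q$ and to Beckner \cite{Be} in general. Equality holds for the Gaussians
\begin{equation}\label{gauss}
g_\rho(x)=p^{n/2p}\rho^{-n/p}e^{-\pi|x|^2/\rho^2},\qquad \|g_\rho\|_p=1,\qquad \|\widehat g_\rho\|_q=\beta_p^{\,n}.
\end{equation}
Let us say that a complex Banach space $X$ \textit{satisfies Beckner's inequality} if
\begin{equation}\label{beckX}
\Big(\int_{\R^n}\|\widehat F(\xi)\|_X^q\,d\xi\Big)^{1/q}\le
\beta_p^{\,n}\Big(\int_{\R^n}\|F(x)\|_X^p\,dx\Big)^{1/p}
\end{equation}
for all $n$ and all $F\in (L^1\cap L^p)(\R^n;X)$. A function space $L^r$ with $p\le r\le q$ does so, as one sees by applying (\ref{beck}) at each point of the underlying measure space and using Minkowski's inequality twice.

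For matrices there are no points at which to apply (\ref{beck}), an obstacle of the kind met in \cite{CL}. Nor does the embedding of \cite{He} apply, since Beckner's two-point inequality involves the three real directions $A$, $B$ and $iB$. What we shall extend to matrices is the following elementary identity. For complex numbers $a\ne0$, $b$ and $\zeta$,
\begin{equation}\label{phase0}
\frac1r\,\frac{d^2}{ds^2}\,|a+s\zeta b|^r\Big|_{s=0}=|\zeta|^2\alpha+\re(\zeta^2\gamma),
\end{equation}
where $\alpha=\frac r2|a|^{r-2}|b|^2$ and $\gamma=\frac{r-2}2|a|^{r-4}(\overline ab)^2$. Thus $|\gamma|=\frac{|r-2|}{r}\alpha$. It turns out that non-commutativity can only weaken the dependence on the phase of $\zeta$, and that this is enough for (\ref{beckX}).

The use we make of (\ref{beckX}) is contained in the next lemma. It plays the part that Ball's inequality \cite{Ball} plays in the theory of Brascamp--Lieb inequalities. Write $\nu_\rho$ for the Gaussian probability measure $\beta_p^{-nq}\,\widehat g_\rho(\xi)^q\,d\xi$, whose density is proportional to $e^{-\pi q\rho^2|\xi|^2}$.

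\begin{lm}\label{window}
Suppose that $X$ satisfies Beckner's inequality. Let $\Omega$ be a $\sigma$-finite measure space, $T:L^p(\Omega)\to X$ a bounded linear map, and $\kappa:\Omega\to\R^n$ a measurable function. Then for all $f\in L^p(\Omega)$ and $\rho>0$,
\begin{equation}\label{win}
\Big(\int\|T(e^{2\pi i\xi\cdot\kappa}f)\|_X^q\,d\nu_\rho(\xi)\Big)^{1/q}
\le\Big(\int_{\R^n}\|T(g_\rho(\kappa-y)f)\|_X^p\,dy\Big)^{1/p}.
\end{equation}
\end{lm}

\noindent{\bf Proof:} Both sides are seminorms of $f$ bounded by $\|T\|\,\|f\|_p$, so we may assume that $\kappa$ is bounded on the set where $f\neq0$. Then $F(y)=T(g_\rho(y-\kappa)f)$ is continuous and rapidly decreasing, and $\widehat F(\xi)=\widehat g_\rho(\xi)\,T(e^{2\pi i\xi\cdot\kappa}f)$. Insert this in (\ref{beckX}) and divide by $\beta_p^{\,n}$. \qed

\medskip
In our applications $T$ is a non-commutative Fourier transform, and the factor $e^{2\pi i\xi\cdot\kappa}$ changes the norm of $Tf$ very little or not at all. The lemma then lets us cut $f$ into Gaussian pieces at no cost, and small pieces no longer feel the non-commutativity. For this it is essential that the constant in (\ref{beckX}) be exactly Beckner's.

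\section{Definitions and Main Theorems}

Let $\M$ be a von Neumann algebra on a separable Hilbert space. If $\M$ has a normal faithful semifinite trace $\tau$, the norm of $L^r(\M)$ is $\|A\|_r=\tau(|A|^r)^{1/r}$, where $|A|=(A^*A)^{1/2}$. The algebra of all bounded operators gives $\Sc^r$. For general $\M$ we use Haagerup's space $L^r(\M)$. By the reduction theorem \cite{HJX}, it is isometric to a subspace of the closure of an increasing union of spaces $L^r(\M_j,\tau_j)$ in which the traces $\tau_j$ are finite.

\begin{thm}\label{vector}
For $p\le r\le q$, the space $L^r(\M)$ satisfies Beckner's inequality (\ref{beckX}). In particular, so does $\Sc^r$.
\end{thm}

For $x=(a,b)\in\R^{2d}$, define unitary operators on $L^2(\R^d)$ by $U(x)\phi(t)=e^{2\pi i a\cdot t+\pi i a\cdot b}\phi(t+b)$. They satisfy
\begin{equation}\label{ccr}
U(x)U(x')=e^{\pi i\omega(x,x')}U(x+x'),\qquad \omega(x,x')=a'\cdot b-a\cdot b'.
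\end{equation}
The \textit{Weyl transform} $W(f)=\int f(x)U(x)\,dx$ is a contraction from $L^1(\R^{2d})$ to the bounded operators and is unitary from $L^2(\R^{2d})$ onto $\Sc^2$. By interpolation, $\|W(f)\|_q\le\|f\|_p$.

\begin{thm}\label{weyl}
For all $f\in L^p(\R^{2d})$,
\begin{equation}\label{weylineq}
\|W(f)\|_q\le\beta_p^{\,2d}\,\|f\|_p\ ,
\end{equation}
and the constant is the best possible.
\end{thm}

We show in the appendix that no $f\ne0$ gives equality, and we derive a sharp entropy inequality from (\ref{weylineq}).

Next, let $G$ be a second countable Lie group with a left Haar measure. Let $\lambda$ be its left regular representation, $\lambda(f)$ the operator of left convolution by $f$, and $\VN(G)$ the von Neumann algebra generated by $\lambda$. Identifying $f\in L^2(G)$ with $\lambda(f)$ whenever this operator is bounded, we can form the complex interpolation space
\begin{equation}\label{Xq}
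X_q(G)=[\VN(G),L^2(G)]_{2/q}\ .
\end{equation}
We denote its norm by $\|f\|_{(q)}$. It is known that $X_q(G)$ is isometric to $L^q(\VN(G))$, and that $\|f\|_{(q)}$ is the $L^q$ norm of the Fourier transform of $f$ as defined by Kunze \cite{Ku} for unimodular groups and by Terp \cite{Te} in general; see \cite{Ca,CMMP}. If $G$ is unimodular and of type I, with Plancherel measure $\mu$, then
\[
\|f\|_{(q)}^q=\int_{\widehat G}\tr\,|\pi(f)|^q\,d\mu(\pi).
\]

Two standard facts follow from (\ref{Xq}). Call $\varphi(x)=\langle\eta_1,\pi(x)\eta_2\rangle$ a \textit{unit coefficient} if $\pi$ is a continuous unitary representation and $\eta_1,\eta_2$ are unit vectors. Then
\begin{equation}\label{basic}
\|f\|_{(q)}\le\|f\|_p\qquad\text{and}\qquad\|\varphi f\|_{(q)}\le\|f\|_{(q)}\ .
\end{equation}
The first bound comes from $\|\lambda(f)\|\le\|f\|_1$. For the second, multiplication by $\varphi$ is a contraction on $L^2(G)$ because $|\varphi|\le1$, and on $\VN(G)$ because $\lambda\otimes\pi$ is equivalent to a multiple of $\lambda$.

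For a nonempty open set $V\subset G$, put
\[
H_p(G;V)=\sup_{0\ne f\in C_c(V)}\frac{\|f\|_{(q)}}{\|f\|_p}\ ,\qquad H_p(G)=H_p(G;G).
\]
These numbers do not depend on the normalization of Haar measure. Cowling, Martini, M\"uller and Parcet \cite{CMMP} proved that for every Lie group $G$ and every neighborhood $V$ of the identity,
\begin{equation}\label{lower}
H_p(G;V)\ge\beta_p^{\,\dim G},
\end{equation}
and they asked whether this becomes an equality as $V$ shrinks.

\begin{thm}\label{solv}
If $G$ is a connected, simply connected, solvable Lie group, then $H_p(G)=\beta_p^{\,\dim G}$. In particular, the best constant for the Heisenberg group of dimension $2d+1$ is $\beta_p^{\,2d+1}$.
\end{thm}

\begin{thm}\label{local}
Let $G$ be any Lie group, and let $V_s$ be the ball of radius $s$ about the identity in a coordinate chart. There is a constant $c$ such that, for all small $s$,
\[
\beta_p^{\,\dim G}\le H_p(G;V_s)\le\beta_p^{\,\dim G}+c\sqrt s\ .
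\]
\end{thm}

As far as we know, the closest earlier results are the following.
\begin{enumerate}
\item When $q$ is an even integer, the problem reduces to Young's convolution inequality. In this case Klein and Russo \cite{KR} proved Theorem \ref{weyl}, and Theorem \ref{solv} for the Heisenberg groups and some other semidirect products. The best constant in Young's inequality was found by Nielsen \cite{Ni} for simply connected solvable groups, and by Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF} for small neighborhoods in any Lie group.
\item For general $q$ and simply connected nilpotent $G$, Baklouti, Smaoui and Ludwig \cite{BSL} proved $H_p(G)\le\beta_p^{\,\dim G-m/2}$, where $m$ is the dimension of a generic coadjoint orbit. For the Heisenberg group this bound is $\beta_p^{\,d+1}$.
\item For general $q$, the limit in Theorem \ref{local} was known for tori, by work of Andersson, Sj\"olin and Kamaly described in \cite{CMMP}. That paper obtains it for central functions on compact connected groups, and proves a local form of Theorem \ref{weyl} for polyradial functions.
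\end{enumerate}

All four theorems depend on a matrix version of (\ref{phase0}). To avoid the singularities of the norm, we state it for rectangular matrices. Let $\M$ have a normal faithful finite trace $\tau$, and let $\M^2$ be the space of columns $A$ with two entries $A_1,A_2\in\M$. Thus $A^*B=A_1^*B_1+A_2^*B_2\in\M$, and $|A|$ and $\|A\|_r$ are defined as before. Call $A$ \textit{regular} if $A^*A$ is invertible. By the holomorphic functional calculus, $\|A\|_r$ is a smooth function on the open set of regular columns. A reader interested only in $\Sc^r$ and Theorem \ref{weyl} may take $\M$ to be a matrix algebra.

\begin{lm}\label{phase}
Let $1<r<\infty$, let $A,B\in\M^2$, and let $A$ be regular. There are $\alpha\ge0$ and $\gamma\in\C$ such that, for all $\zeta\in\C$,
\begin{equation}\label{phase1}
\frac1r\,\frac{d^2}{ds^2}\,\|A+s\zeta B\|_r^r\Big|_{s=0}=|\zeta|^2\alpha+\re(\zeta^2\gamma),
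\qquad\text{and}\qquad|\gamma|\le\frac{|r-2|}{r}\,\alpha\ .
\end{equation}
\end{lm}

\noindent{\bf Proof:} Give $L^2(\M)$ the inner product $\langle Y,Z\rangle=\tau(Y^*Z)$. Let $L$ and $R$ be left and right multiplication by $|A|$. These are commuting, positive, invertible operators, and the antiunitary map $Y\mapsto Y^*$ interchanges them. Put
\[
k(a,b)=\frac{a^{r-2}-b^{r-2}}{a^2-b^2}\ ,
\]
extended continuously to $a=b$. This function is symmetric and does not change sign. By Cauchy's formula, the derivative of $P\mapsto P^{r/2-1}$ at $P=A^*A$ is the operator $k=k(L,R)$.

With $P_s=(A+sB)^*(A+sB)$, we have $\frac1r\frac d{ds}\tau(P_s^{r/2})=\frac12\tau(P_s^{r/2-1}P_s')$. Hence the left side of the identity in (\ref{phase1}), for $\zeta=1$, equals
\[
\tau(|A|^{r-2}B^*B)+\tfrac12\langle P_0',kP_0'\rangle\ .
\]
Let $Y=|A|^{-1}A^*B$. Then $P_0'=LY+RY^*$, and $Y^*Y\le B^*B$ because $A|A|^{-2}A^*$ is a projection. Since $\langle RY^*,kRY^*\rangle=\langle LY,kLY\rangle$, expanding and replacing $B$ by $\zeta B$ gives the identity in (\ref{phase1}), with
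\[
\alpha=\tau(|A|^{r-2}B^*B)+\langle Y,L^2kY\rangle\ ,\qquad\gamma=\langle Y^*,LRkY\rangle\ .
\]
From $Y^*Y\le B^*B$, the Schwarz inequality, and the symmetry of $ab\,k(a,b)$,
\[
\alpha\ge\langle Y,(R^{r-2}+L^2k)Y\rangle\ ,\qquad|\gamma|\le\langle Y,LR\,|k|\,Y\rangle\ .
\]
Now $b^{r-2}+a^2k(a,b)=(a^r-b^r)/(a^2-b^2)>0$. If $a/b=e^{2t}$, the ratio of $ab\,|k(a,b)|$ to this quantity is
\begin{equation}\label{sinh}
\frac{ab\,|a^{r-2}-b^{r-2}|}{|a^r-b^r|}=\frac{\sinh(|r-2|\,t)}{\sinh(rt)}\le\frac{|r-2|}r\ ,
\end{equation}
because $|r-2|<r$ and $\sinh$ is convex on $[0,\infty)$. The spectral theorem for the pair $L,R$ finishes the proof. \qed

\medskip
Second derivatives of trace norms are also the basis of the sharp convexity inequalities of \cite{BCL} and \cite{RX}. The ratio $|r-2|/r$ is familiar from the angle of analyticity of diffusion semigroups, for whose non-commutative theory see \cite{Kr}.

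\section{Proof of Theorem \ref{vector}}

Following Beckner, we pass from the Fourier transform to the Mehler operator. For $z\in\C$ and a polynomial $P$ in one variable with coefficients in a complex Banach space, put
\[
T_zP(x)=\big(e^{(1-z^2)D^2/2}P\big)(zx),
\]
where $D$ is differentiation. This operator multiplies the $j$th Hermite polynomial by $z^j$. For any $1<p\le q<\infty$, it is a contraction from scalar $L^p$ to scalar $L^q$ of the standard Gaussian measure if and only if \cite{We,Ep,Ja}
\begin{equation}\label{weis}
(q-1)(\re zm)^2+(\im zm)^2\le(p-1)(\re m)^2+(\im m)^2\qquad\text{for all }m\in\C\ .
\end{equation}
We need only one value of $z$, but the proof covers all of them. In the next theorem and its proof, $p$ and $q$ need not be dual.

\begin{thm}\label{mehler}
Let $1<p\le r\le q<\infty$, and let $z$ satisfy (\ref{weis}). If $P$ is a polynomial with coefficients in $L^r(\M)$ and $x$ is a standard Gaussian variable, then
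\begin{equation}\label{hyper}
\big(\E\,\|T_zP(x)\|_r^q\big)^{1/q}\le\big(\E\,\|P(x)\|_r^p\big)^{1/p}.
\end{equation}
\end{thm}

\noindent{\bf Proof:} Both sides depend continuously on the finitely many coefficients of $P$. By the reduction theorem, we may therefore assume that $\M$ has a finite trace and that the coefficients lie in $\M$. (For $\Sc^r$, approximate them by finite matrices.)

\medskip
\textit{(Step One: The infinitesimal inequality)} For a regular $A\in\M^2$ and any $B\in\M^2$, write $N=\|A\|_r$, and let $N'[B]$ and $N''[B]$ be the first two derivatives of $s\mapsto\|A+sB\|_r$ at $s=0$. We claim that
\begin{equation}\label{inf}
N\,N''[zB]+(q-1)N'[zB]^2\le N\,N''[B]+(p-1)N'[B]^2.
\end{equation}
By homogeneity we may take $N=1$. Put $m=\tau(|A|^{r-2}A^*B)$ and $B_0=B-mA$, and let $\alpha,\gamma$ be the numbers that Lemma \ref{phase} assigns to $A$ and $B_0$. Since $\tau(|A|^{r-2}A^*B_0)=0$, we have, for small complex $w$,
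\[
\|A+wB_0\|_r=1+\tfrac12\big(|w|^2\alpha+\re(w^2\gamma)\big)+O(|w|^3).
\]
Now $A+s\zeta B=(1+s\zeta m)(A+wB_0)$ with $w=s\zeta/(1+s\zeta m)$. Expanding in $s$ gives
\[
N'[\zeta B]=\re\zeta m\ ,\qquad N''[\zeta B]=(\im\zeta m)^2+|\zeta|^2\alpha+\re(\zeta^2\gamma).
\]
The terms of (\ref{inf}) that contain $m$ are those of (\ref{weis}). It remains to check that
\begin{equation}\label{rest}
(1-|z|^2)\alpha+\re\big((1-z^2)\gamma\big)\ge0\ .
\end{equation}
Condition (\ref{weis}) stays true if both $p$ and $q$ are replaced by $r$. It then says that $r(1-|z|^2)|m|^2+(r-2)\re((1-z^2)m^2)\ge0$ for all $m\in\C$, that is,
\[
1-|z|^2\ge\frac{|r-2|}r\,|1-z^2|\ .
\]
Together with the bound on $|\gamma|$ in Lemma \ref{phase}, this proves (\ref{rest}).

\medskip
\textit{(Step Two: A monotone quantity)} We integrate (\ref{inf}) along the flow introduced for scalar functions by Janson \cite{Ja}; see also \cite{IV}. Fix $\varepsilon>0$. For $0\le t\le1$ and real $x,y$, let $u(t,x,y)$ be the regular column whose entries are
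\[
\big(e^{(1-t)(1-z^2)D^2/2}P\big)(y+zx)\qquad\text{and}\qquad\varepsilon\mathbf 1\ ,
\]
and let $N(t,x,y)=\|u(t,x,y)\|_r$. Put $\Box=2\partial_t+\partial_y^2-\partial_x^2$. Then $\Box u=0$ and $u_x=zu_y$. With $B=u_y$, the chain rule gives $N_y=N'[B]$, $N_x=N'[zB]$ and $\Box N=N''[B]-N''[zB]$. Thus (\ref{inf}) reads
\begin{equation}\label{inf2}
N\,\Box N+(p-1)N_y^2-(q-1)N_x^2\ge0\ .
\end{equation}

Let $\E_x$ and $\E_y$ denote integration against centered Gaussian measures of variances $1-t$ and $t$, respectively, and define
\[
S(t,y)=\E_xN^q,\qquad I(t)=\E_yS^{p/q}.
\]
The operator $u^*u$ is a polynomial in $t,x,y$ and is at least $\varepsilon^2$. Cauchy's formula, on a contour at distance $\varepsilon^2/2$ from the interval $[\varepsilon^2,\|u^*u\|]$, shows that $N$ and its derivatives grow at most polynomially. Moreover, $N$ is bounded away from zero. Hence $I$ is continuous on $[0,1]$, and on $(0,1)$ we may differentiate under the integrals and use the heat equation for the Gaussian densities. We find
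\[
2I'=\frac pq\,\E_y\,S^{p/q-1}\Big(\E_x\,\Box(N^q)-\frac{q-p}q\,\frac{S_y^2}S\Big).
\]
Here $\Box(N^q)=qN^{q-2}\big(N\,\Box N+(q-1)(N_y^2-N_x^2)\big)$, while the Schwarz inequality gives $S_y^2\le q^2S\,\E_x(N^{q-2}N_y^2)$. Therefore
\[
2I'\ge p\,\E_y\,S^{p/q-1}\,\E_x\,N^{q-2}\big(N\,\Box N+(p-1)N_y^2-(q-1)N_x^2\big)\ge0
\]
by (\ref{inf2}). As $\varepsilon\to0$, the inequality $I(0)\le I(1)$ becomes (\ref{hyper}). \qed

\medskip
\noindent{\bf Proof of Theorem \ref{vector}:} Let $p$ and $q$ be dual again, and take $z=i\sqrt{p-1}$. Then (\ref{weis}) is an identity, and $1-z^2=p$. Suppose first that $n=1$ and $F(x)=P(\sqrt{2\pi p}\,x)e^{-\pi x^2}$. Shifting the contour of integration,
\[
\widehat F(\xi)=e^{-\pi\xi^2}\int P\big(\sqrt{2\pi p}\,(x+i\xi)\big)e^{-\pi x^2}dx
=e^{-\pi\xi^2}\,(T_zP)\big(\sqrt{2\pi q}\,\xi\big).
\]
Thus $\int\|F\|_r^p=p^{-1/2}\,\E\|P\|_r^p$ and $\int\|\widehat F\|_r^q=q^{-1/2}\,\E\|T_zP\|_r^q$, so that (\ref{hyper}) is (\ref{beckX}). Such functions $F$ are dense in $L^1\cap L^p$, and Fatou's lemma completes the case $n=1$.

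For $n>1$, let $F_1(x_1,\xi')$ be the transform of $F$ in the last $n-1$ variables. The one-dimensional case and Minkowski's inequality give
\[
\|\widehat F\|_{L^q}\le\beta_p\|F_1\|_{L^q_{\xi'}L^p_{x_1}}\le\beta_p\|F_1\|_{L^p_{x_1}L^q_{\xi'}}\ ,
\]
and induction on $n$ finishes the proof. \qed

\section{Proof of Theorems \ref{weyl}, \ref{solv} and \ref{local}}

By Theorem \ref{vector} with $r=q$, Lemma \ref{window} is now available for $X=\Sc^q$ and for $X=X_q(G)$.

\medskip
\noindent{\bf Proof of Theorem \ref{weyl}:} By (\ref{ccr}), $U(y)W(f)U(y)^*=W(e^{2\pi i\omega(y,\cdot)}f)$. Since $\omega$ is nondegenerate, multiplying $f$ by any character of $\R^{2d}$ leaves $\|W(f)\|_q$ unchanged. Lemma \ref{window}, with $n=2d$ and $\kappa(x)=x$, gives
\begin{equation}\label{wloc}
\|W(f)\|_q\le\Big(\int\|W(g_\rho(\cdot-y)f)\|_q^p\,dy\Big)^{1/p}.
\end{equation}
We compare $g_\rho(\cdot-y)f$ with $f(y)e^{\pi i\omega(y,\cdot)}g_\rho(\cdot-y)$, whose Weyl transform is $f(y)U(y)W(g_\rho)$. Estimating the transform of the difference by its $L^p$ norm, we get
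\[
\|W(f)\|_q\le\|W(g_\rho)\|_q\|f\|_p+\Big(\int g_\rho(v)^p\int|f(y+v)-e^{\pi i\omega(y,v)}f(y)|^p\,dy\,dv\Big)^{1/p}.
\]
The inner integral is bounded and tends to zero with $v$, and $g_\rho^p$ is an approximate identity. Hence the last term vanishes as $\rho\to0$.

The operator $W(e^{-\pi|x|^2/\rho^2})$ has the kernel $\rho^d\exp(-\pi|t-t'|^2/\rho^2-\pi\rho^2|t+t'|^2/4)$. By Mehler's formula, its eigenvalues are $(1-\mu)^d\mu^{j_1+\dots+j_d}$, where the $j_l$ are nonnegative integers and $\mu=(2-\rho^2)/(2+\rho^2)$. For small $\rho$, therefore,
\begin{equation}\label{therm}
\|W(g_\rho)\|_q=\left(\frac{p^{1/p}\,(1-\mu)}{\rho^{2/p}\,(1-\mu^q)^{1/q}}\right)^{d}.
\end{equation}
Since $1-\mu\sim\rho^2$, this tends to $\beta_p^{\,2d}$ as $\rho\to0$. Both (\ref{weylineq}) and its sharpness follow. \qed

\medskip
On a general group we have no formula like (\ref{therm}), and we use multilinear complex interpolation \cite[Theorem 4.4.1]{BL} in its place. Let $\chi(t)=(1-|t|/\delta)_+$, where $\delta>0$, so that $\|\widehat\chi\|_1=1$. If $\psi\in L^2(\R)$ has a bounded Fourier transform, then the transform of the integrable function $\chi(\cdot-y)\psi$ is bounded by $\|\widehat\psi\|_\infty$. The spectral theorem then shows that, for any one-parameter subgroup $a(t)$ of $G$,
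\begin{equation}\label{onepar}
\Big\|\int\chi(t-y)\psi(t)\,\lambda(a(t))\,dt\Big\|\le\|\widehat\psi\|_\infty\ .
\end{equation}

Theorem \ref{solv} will follow by induction from a more general statement.

\begin{thm}\label{ext}
Let $\kappa$ be a continuous homomorphism of a Lie group $G$ onto $\R$, with kernel $G_1$. Then $H_p(G)\le\beta_p\,H_p(G_1)$.
\end{thm}

\noindent{\bf Proof:} Choose a one-parameter subgroup with $\kappa(a(t))=t$. The map $(t,x)\mapsto a(t)x$ identifies $\R\times G_1$ with $G$, and $dt\,dx$ with a left Haar measure. For functions $\psi$ on $\R$ and $h$ on $G_1$, put
\[
\Lambda_y(\psi,h)(a(t)x)=\chi(t-y)\psi(t)h(x).
\]
The norm of this function in $L^2(G)$ is at most $\|\widehat\psi\|_2\|h\|_2$. If $\widehat\psi\in L^2\cap L^\infty$ and $h\in L^2(G_1)\cap\VN(G_1)$, convolution by it is the product of the operator in (\ref{onepar}) and convolution by $h$ along the cosets of $G_1$. The second factor has norm $\|h\|_{\VN(G_1)}$, because the restriction of $\lambda$ to $G_1$ is a multiple of the regular representation of $G_1$. Interpolating between these two bounds,
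\begin{equation}\label{prod}
\|\Lambda_y(\psi,h)\|_{(q)}\le\|\widehat\psi\|_q\,\|h\|_{(q)}\le H_p(G_1)\,\|\widehat\psi\|_q\,\|h\|_p\ .
\end{equation}

Let $f\in C_c(G)$ and $f_t(x)=f(a(t)x)$. Each $e^{2\pi i\xi\kappa}$ is a character of $G$, so by (\ref{basic}) multiplication by it preserves $\|\cdot\|_{(q)}$. Lemma \ref{window}, with $n=1$, gives
\[
\|f\|_{(q)}\le\Big(\int\|g_\rho(\kappa-y)f\|_{(q)}^p\,dy\Big)^{1/p}.
\]
Compare $g_\rho(\kappa-y)f$ with $\Lambda_y(g_\rho(\cdot-y),f_y)$. By (\ref{prod}), (\ref{gauss}) and (\ref{basic}),
\[
\|f\|_{(q)}\le\beta_pH_p(G_1)\|f\|_p+\Big(\int g_\rho(v)^p\int\|f_{y+v}-\chi(v)f_y\|_{L^p(G_1)}^p\,dy\,dv\Big)^{1/p}.
\]
As before, the last term vanishes as $\rho\to0$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{solv}:} The trivial group has $H_p=1$. If $\dim G\ge1$, the Lie algebra of $G$ has a nonzero linear functional that vanishes on commutators. Since $G$ is simply connected, it integrates to a homomorphism onto $\R$. The kernel $G_1$ is solvable, and it is connected and simply connected because $G$ is diffeomorphic to $\R\times G_1$. Theorem \ref{ext} and induction give $H_p(G)\le\beta_p^{\,\dim G}$. The opposite inequality is (\ref{lower}). \qed

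\medskip
A general Lie group need not have any nontrivial characters. However, on a small ball the characters of a coordinate chart are close to unit coefficients. We shall reduce the width of the Gaussian by a fixed factor at a time, and the resulting errors will be summable. This induction on scales is modeled on \cite{BBBCF}.

\medskip
\noindent{\bf Proof of Theorem \ref{local}:} In view of (\ref{lower}), only the upper bound needs proof. Small balls in different charts are comparable, so we are free to choose the chart. Let $Z_1,\dots,Z_n$ be a basis of the Lie algebra, and identify a neighborhood $\Omega$ of $0$ in $\R^n$ with a neighborhood of the identity by
\begin{equation}\label{chart}
x\mapsto\exp(x_1Z_1)\cdots\exp(x_nZ_n).
\end{equation}
Products and inverses below are taken in $G$, and sums and differences in $\R^n$. After multiplying the basis by a small number, we may assume that the closed ball $K=\{|x|\le2\}$ satisfies $K^{-1}KK\subset\Omega$. On $\Omega$, Haar measure is $J(x)\,dx$, with $J$ smooth and positive. The letter $c$ denotes constants that depend only on $G$, the chart and $p$.

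\medskip
\textit{(Step One: Approximate characters)} Let $e_\xi(x)=e^{2\pi i\xi\cdot x}$ on $\Omega$, and $e_\xi=1$ elsewhere. We claim that for $y\in K$, $\xi\in\R^n$ and $0<\ell\le1$, there is a unit coefficient $\varphi$ with
\begin{equation}\label{appr}
|\varphi(x)-e_\xi(x)|\le c\,|x-y|\,\big(\ell|\xi|+\ell^{-1}\big)\qquad\text{for all }x\in K.
\end{equation}
Let $v$ be the positive multiple of $(1-|a|/\ell)_+$ that has norm one in $L^2(G)$. Its Lipschitz constant is at most $c\,\ell^{-1-n/2}$, and its integral is at most $c\,\ell^{n/2}$. Define, for $x\in G$,
\[
\varphi(x)=e_\xi(y)\int e_\xi(xa)\,v(y^{-1}xa)\,\overline{e_\xi(ya)}\,v(a)\,J(a)\,da\ .
\]
This is a unit coefficient of $\lambda$, since the functions $b\mapsto e_\xi(b)v(y^{-1}b)$ and $a\mapsto e_\xi(ya)v(a)$ have norm one. For $x,y,a\in K$,
\[
|y^{-1}xa-a|\le c\,|x-y|\qquad\text{and}\qquad|(xa-x)-(ya-y)|\le c\,|a|\,|x-y|\ .
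\]
The second bound holds because the smooth function $xa-x$ vanishes at $a=0$, so that its derivative in $x$ is $O(|a|)$. By the first bound, replacing $v(y^{-1}xa)$ by $v(a)$ changes $\varphi(x)$ by at most $c|x-y|/\ell$. By the second, $e_\xi(y)e_\xi(xa)\overline{e_\xi(ya)}$ differs from $e_\xi(x)$ by at most $c\,\ell|\xi||x-y|$ on the support of $v$. This proves (\ref{appr}).

The claim extends to all $y\in\R^n$, because replacing $y$ by the nearest point of $K$ does not increase $|x-y|$ for $x\in K$.

\medskip
\textit{(Step Two: Changing the scale)} Let $h\in L^p(G)$ be supported in $K$, and let $y\in\R^n$ and $0<\rho\le1$. Take $\varphi$ as in (\ref{appr}), with $-\xi$ in place of $\xi$ and with $\ell=\sqrt\rho$. By (\ref{basic}),
\begin{align*}
\|h\|_{(q)}&\le\|\varphi e_\xi h\|_{(q)}+\|(1-\varphi e_\xi)h\|_p\\
&\le\|e_\xi h\|_{(q)}+c\,\rho^{-1/2}(1+\rho|\xi|)\,\big\|\,|\cdot-y|\,h\big\|_p\ .
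\end{align*}
Integrate against $\nu_\rho$, noting that $\int\rho|\xi|\,d\nu_\rho$ does not depend on $\rho$. H\"older's inequality and Lemma \ref{window} yield
\begin{equation}\label{step}
\|h\|_{(q)}\le\Big(\int_{\R^n}\|g_\rho(\cdot-w)h\|_{(q)}^p\,dw\Big)^{1/p}+c\,\rho^{-1/2}\,\big\|\,|\cdot-y|\,h\big\|_p\ .
\end{equation}

Now fix $f\in C_c(V_s)$, with $s\le1$, and put
\[
\Phi(\rho)=\Big(\int_{\R^n}\|g_\rho(\cdot-y)f\|_{(q)}^p\,dy\Big)^{1/p}.
\]
With $h=f$, $y=0$ and $\rho=s$, (\ref{step}) gives $\|f\|_{(q)}\le\Phi(s)+c\sqrt s\,\|f\|_p$. Next apply (\ref{step}) to $h=g_\rho(\cdot-y)f$, and take the $L^p$ norm in $y$. We have
\[
g_\rho(x-y)\,g_\rho(x-w)=g_{\rho/\sqrt2}\Big(x-\frac{y+w}2\Big)\,g_{\sqrt2\rho}(y-w),
\]
the substitution $(y,w)\mapsto(\frac{y+w}2,y-w)$ preserves Lebesgue measure, and the integral of $|x|^pg_\rho(x)^p$ is a constant times $\rho^p$. It follows that
\[
\Phi(\rho)\le\Phi(\rho/\sqrt2)+c\sqrt\rho\,\|f\|_p\ .
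\]
Summing over $\rho=2^{-j/2}s$, $j\ge0$, we arrive at
\begin{equation}\label{summed}
\|f\|_{(q)}\le\limsup_{\rho\to0}\Phi(\rho)+c\sqrt s\,\|f\|_p\ .
\end{equation}

\medskip
\textit{(Step Three: The limit)} Let $\delta\le n^{-1/2}$ and $|y|\le1$. The function $\chi_y(x)=\prod_j\chi(x_j-y_j)$ is supported in $K$. Let $m_\delta(y)$ be the maximum of $1/J$ on its support. Given $\psi_1,\dots,\psi_n\in L^2(\R)$, consider the function on $G$
\[
h(x)=J(x)^{-1}\chi_y(x)\,\psi_1(x_1)\cdots\psi_n(x_n).
\]
Its norm in $L^2(G)$ is at most $m_\delta(y)^{1/2}\prod\|\widehat\psi_j\|_2$. By (\ref{chart}), $\lambda(h)$ is a product of $n$ operators of the form appearing in (\ref{onepar}), and so $\|\lambda(h)\|\le\prod\|\widehat\psi_j\|_\infty$. Interpolation gives $\|h\|_{(q)}\le m_\delta(y)^{1/q}\prod\|\widehat\psi_j\|_q$. Since $g_\rho$ is a product of one-dimensional Gaussians,
\[
\|J^{-1}\chi_y\,g_\rho(\cdot-y)\|_{(q)}\le m_\delta(y)^{1/q}\,\beta_p^{\,n}.
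\]
Compare $g_\rho(\cdot-y)f$ with $f(y)J(y)\,J^{-1}\chi_y\,g_\rho(\cdot-y)$, understood to be zero for $|y|>1$. By (\ref{basic}),
\begin{align*}
\Phi(\rho)\le{}&\beta_p^{\,n}\Big(\int|f(y)|^pJ(y)^p\,m_\delta(y)^{p/q}\,dy\Big)^{1/p}\\
&+\Big(\int_K\int_{\R^n}\Big|f(x)-\frac{f(y)J(y)\chi_y(x)}{J(x)}\Big|^p g_\rho(x-y)^p\,dy\,J(x)\,dx\Big)^{1/p}.
\end{align*}
In the last term, the function inside the absolute value is bounded and continuous, and it vanishes for $y=x$. That term therefore tends to zero with $\rho$. Letting $\delta\to0$ afterwards, and using $p-p/q=1$, we obtain $\limsup_{\rho\to0}\Phi(\rho)\le\beta_p^{\,n}\|f\|_p$. With (\ref{summed}), this proves the theorem. \qed

\appendix
\section{Appendix: Remarks on Theorem \ref{weyl}}

By duality, (\ref{weylineq}) is equivalent to
\[
\|f\|_q\le\beta_p^{\,2d}\,\|W(f)\|_p\ .
\]
When $W(f)$ has rank one, $f$ is a radar ambiguity function, and Lieb \cite{Li} showed that the best constant under this restriction is $(2/q)^{d/q}$. Theorem \ref{weyl} gives the best constant without any restriction on the rank.

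Having all exponents at our disposal, we can also differentiate at $p=2$, where (\ref{weylineq}) is an equality. The result is an operator version of the entropic uncertainty principle of Hirschman and Beckner \cite{Be}.

\begin{thm}
Let $f$ be a Schwartz function on $\R^{2d}$ with $\|f\|_2=1$, and let $\varrho$ be the density matrix $W(f)^*W(f)$. Then
\[
-\tr(\varrho\log\varrho)-\int|f|^2\log|f|^2\,dx\ \ge\ 2d\,\log(e/2),
\]
and the constant is the best possible.
\end{thm}

\noindent{\bf Proof:} Regard $\log\|W(f)\|_q-\log\|f\|_p-2d\log\beta_p$ as a function of $1/q$. It is nonpositive for $1/q<1/2$ and vanishes at $1/2$, so its derivative there is nonnegative. That derivative is the left side of the asserted inequality minus the right side. If $f$ is a multiple of $e^{-\pi|x|^2/\rho^2}$, the entropy of $|f|^2$ is $d\log(e\rho^2/2)$. From the eigenvalues found before (\ref{therm}), the entropy of $\varrho$ is $d\log(e/(2\rho^2))+o(1)$ as $\rho\to0$. This proves sharpness. \qed

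\medskip
Klein and Russo \cite{KR} found that, in contrast to (\ref{beck}), their inequalities have no maximizers. For the Weyl transform this also persists for all exponents, the reason being that (\ref{sinh}) is strict for $r>2$ and $a\ne b$.

\begin{thm}
For $1<p<2$ and $f\ne0$, the inequality (\ref{weylineq}) is strict.
\end{thm}

\noindent{\bf Proof:} Suppose that $f_0\ne0$ gives equality. By (\ref{wloc}) and (\ref{weylineq}), so does $g_1(\cdot-y)f_0$ for almost every $y$, and hence, by continuity, for every $y$. Thus, with $f=g_1f_0$, the function $e^{sx_1}f$ is a maximizer for every real $s$. Put $h=|f|^{p-2}f$, and
\[
A_s=W(e^{sx_1}f),\qquad B_s=W(e^{(p-1)sx_1}h).
\]
Because of the Gaussian factor, $e^{c|x|}f\in L^1$ and $e^{c|x|}h\in L^1\cap L^2$ for every $c$, so both families are differentiable in operator norm. As $W$ is unitary from $L^2$ onto $\Sc^2$, the Euler--Lagrange equation for $e^{sx_1}f$ reads $A_s|A_s|^{q-2}=c_sB_s$, with $c_s>0$. In particular,
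\begin{equation}\label{EL}
A_s^*B_s=B_s^*A_s\ .
\end{equation}
Normalize $f$ so that the compact operator $A=A_0$ has operator norm one, and let $B=c_0B_0=A|A|^{q-2}$. Let $\Pi$ and $\Pi'$ be the spectral projections of $|A|$ and $|A^*|$ for the eigenvalue $1$.

The momentum operator $Z=(2\pi i)^{-1}\partial/\partial t_1$ satisfies $e^{isZ}W(f)e^{-isZ}=W(e^{isx_1}f)$. The conjugates of $A$, $B$ and their adjoints by $e^{isZ}$ are therefore norm differentiable in $s$, and by Cauchy's formula the same holds for $\Pi$. All these operators consequently preserve the domain of $Z$. Since $\Pi$ has finite rank, its range lies in that domain. Moreover $W(x_1f)=[Z,A]$ and $c_0W(x_1h)=[Z,B]$. Differentiating (\ref{EL}) at $s=0$, and using $A^*B=B^*A=|A|^q$, we find that on the domain of $Z$,
\[
p\,(A^*ZB-B^*ZA)=(2-p)\,\big(Z|A|^q-|A|^qZ\big).
\]
Apply this to a vector $\phi$ in the range of $\Pi$, and put $\phi'=A\phi=B\phi$. With the polar decomposition $A=V|A|$, and since $p/(2-p)=q/(q-2)$, the result is
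\[
(1-|A|^q)\,Z\phi=\frac q{q-2}\,|A|\,(1-|A|^{q-2})\,V^*Z\phi'.
\]
By the strict form of (\ref{sinh}), the function $\frac q{q-2}\,a(1-a^{q-2})/(1-a^q)$ is less than $1$ on $[0,1)$. As $1$ is isolated in the spectrum of $|A|$, this function is at most some $\theta<1$ on the rest of the spectrum. Since $\Pi V^*=V^*\Pi'$, we conclude that
\[
\|(1-\Pi)Z\phi\|\le\theta\,\|(1-\Pi')Z\phi'\|\ .
\]
The same argument applies to $A^*$, the Weyl transform of $\overline{f(-x)}$, and gives this inequality with the two norms interchanged. Both norms therefore vanish. So $Z$ leaves the finite-dimensional range of $\Pi$ invariant, which is impossible because $Z$ has no eigenvectors. \qed

\end{document}
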